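\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathbb V}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\HH}{{\mathfrak H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dv}{\mathrm{div}}

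\title[Calabi--Yau threefolds and the Siegel space]{Calabi--Yau threefolds whose moduli space is a Siegel modular sixfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an explicit family of projective Calabi--Yau threefolds with canonical singularities whose middle intersection cohomology is the canonical variation of Hodge structure of B.~Gross over the Siegel space of genus three. Its Hodge numbers are $(1,6,6,1)$. The family is universal for locally trivial deformations, and its base is the complement of the divisor of a Siegel modular form. This solves Gross's realization problem, among singular Calabi--Yau varieties, for an irreducible tube domain of rank three. The threefolds have simply connected Moishezon crepant resolutions, with $h^{1,1}=34$ and $h^{2,1}=7$. As a consequence, the primitive third cohomology of every abelian threefold is the intersection cohomology of a Calabi--Yau threefold.
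\end{abstract}

\maketitle

\section{Introduction}

Periods identify the moduli spaces of elliptic curves and of polarized K3 surfaces with open subsets of locally symmetric varieties. The candidates for such a picture in higher dimension were found by Gross \cite{G}. Over every irreducible tube domain of rank $n$ he constructed a canonical polarized variation of Hodge structure (PVHS) $\V_{can}$ of weight $n$ with $h^{n,0}=1$, and he asked for its geometric realization. In rank three there are four of them. Their Hodge numbers are $(1,h,h,1)$ with $h=6,9,15,27$, and their groups are $\Sp_6$, $SU(3,3)$, $SO^*(12)$ and $E_7$.

For $SU(n,n)$, Dolgachev proposed the double covers of $\P^n$ branched along $2n+2$ hyperplanes. Gerkmann, Sheng, van Straten and Zuo \cite{GSSZ} ruled this out for $n=3$, and Sheng, Xu and Zuo \cite{SXZ} for all $n\ge3$, by proving that the monodromy is Zariski dense. The known families of Calabi--Yau threefolds with Hermitian PVHS live over the product of a half plane and a type IV domain \cite{Bo,V}, or over a ball \cite{R,GvG}. We refer to \cite{FL} for a survey and to \cite{HSYZ} for recent work. To our knowledge, none of Gross's variations of rank at least three has been realized by Calabi--Yau varieties, smooth or singular.

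We consider the first case, the Siegel space $\HH_3$. Here $\V_{can}$ is the primitive third cohomology of polarized abelian threefolds. The Kummer construction is of no help, because $-1$ changes the sign of the holomorphic $3$-form. This case was singled out as open by Garbagnati and van Geemen.

\begin{question}[\cite{G}, \cite{GvG}]\label{question}
Is $\V_{can}$ over $\HH_3$ the variation of Hodge structure of a family of Calabi--Yau threefolds?
\end{question}

By a \emph{Calabi--Yau (CY) threefold} we mean a normal complex projective threefold with canonical singularities and trivial canonical sheaf whose smooth locus is simply connected. The last condition excludes abelian threefolds, products, and their quasi-\'etale quotients. With this definition the answer is yes.

The examples are easy to write down. Let $b$ and $N$ be forms of bidegrees $(1,1)$ and $(2,2)$ on $\P^1_x\times\P^1_t$, and put $M=b^2-4N$. Four lines $x=\mathrm{const}$ are tangent to the curve $M=0$, and four lines $t=\mathrm{const}$ are tangent to the curve $N=0$. Let $R(x)$ and $T(t)$ be cubic forms defining three lines of the first kind and three of the second. Our threefolds are crepant models of
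\begin{equation}\label{eq:main}
y^2=R(x)\,T(t)\,w\,\big((w-b)^2-4N\big).
\end{equation}

\begin{theorem}\label{thm:main}
There are a congruence subgroup $\Gamma\subset\Sp_6(\Q)$, a nonzero modular form $\Phi$ for $\Gamma$, and a projective family
$$
f:\mathcal X\longrightarrow S=\Gamma\backslash\{\tau\in\HH_3\mid\Phi(\tau)\ne0\}
$$
of crepant models of threefolds \eqref{eq:main}, with the following properties.
\begin{itemize}
\item[(1)] Every fiber $X_s$ is a CY threefold. Its singular locus consists of a smooth elliptic curve $M_s$ of transversal $A_1$-singularities and nine ordinary double points.
\item[(2)] The groups $IH^3(X_s,\Q)$ form a variation of Hodge structure isomorphic to $\V_{can}|_S$.
\item[(3)] For every $s\in S$ the Kodaira--Spencer map $T_sS\to H^1(X_s,T_{X_s})$ is bijective. Thus $f$ is the Kuranishi family of locally trivial deformations of each of its fibers.
\end{itemize}
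\end{theorem}

This is the type of uniformization that Dolgachev's conjecture predicted for hyperplane arrangements. For smooth models we obtain the following.

\begin{theorem}\label{thm:smooth}
Every $X_s$ has a crepant resolution $\hat X_s$, which is a simply connected Moishezon manifold with trivial canonical bundle, $h^{1,1}=34$ and $h^{2,1}=7$. There is an isomorphism of Hodge structures
$$
H^3(\hat X_s,\Q)\simeq\V_{can,s}\oplus H^1(M_s,\Q)(-1).
$$
\end{theorem}

The first consequence is an analogue of the Kummer surface in dimension three.

\begin{corollary}\label{cor:abelian}
For every polarized complex abelian threefold $A$ there is a CY threefold $X$ with $IH^3(X,\Q)\simeq H^3(A,\Q)_{pr}$ as Hodge structures.
\end{corollary}

\begin{corollary}\label{cor:moduli}
The moduli space $\mathfrak M$ of the equations \eqref{eq:main} is irreducible and birational to a Siegel modular variety of genus three. The monodromy group of $f$ on $IH^3$ is an arithmetic subgroup of $\Sp_6\subset\Sp_{14}$, and the points where $IH^3$ has complex multiplication are dense in $S$.
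\end{corollary}

The limits of these results should be stated. The manifolds $\hat X_s$ are not K\"ahler, and $X_s$ has no projective crepant resolution (Remark \ref{rem:nonkahler}). Moreover $h^{2,1}(\hat X_s)$ exceeds $\dim S$ by one. So we do not answer Question \ref{question} for smooth projective CY threefolds, and we prove nothing about the other three domains of rank three.

Our starting point is the hyperelliptic locus of \cite{GSSZ,SXZ} (see also \cite{Te}), where a double cover of $\Sym^3\P^1$ is a quotient of the cube of a hyperelliptic curve. That locus has dimension five, one too few. Replacing $\P^1$ by an elliptic curve supplies the sixth parameter, but the double cover is then no longer CY. We repair this with the classical association of six lines in the plane \cite{DO}. The proof has three steps.

\textbf{Step 1}: We resolve \eqref{eq:main} and compute its topology. The outcome is that $IH^3$ has dimension $14$.

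\textbf{Step 2}: By a theorem of Marcucci and Naranjo \cite{MN}, a general abelian threefold with a polarization of type $(1,1,2)$ is the Prym variety $P$ of a double cover $C\to E$ of an elliptic curve branched in six points. These points give six lines in each fiber of the plane bundle $\Sym^3E\to\Pic^3E$. Association acts on this family of arrangements as an involution of $\Pic^3E$, with quotient $\P^1_t$. We find two more invariant functions $x$ and $w$, and obtain a dominant rational map from $C^3$ to a threefold \eqref{eq:main}. This is the main step.

\textbf{Step 3}: We show that a general equation \eqref{eq:main} arises in this way. Pullback then gives a nonzero morphism from $IH^3$ to the irreducible variation $H^3(P)_{pr}$, which also has rank $14$.

\section{Calabi--Yau threefolds coming from tangent configurations}

We use the same letter for a form and for its divisor of zeros. A \emph{node} is an ordinary double point.

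\subsection{Tangent configurations}\label{subsec:config}

\begin{definition}
Let $b,N$ and $M=b^2-4N$ be as above. Let $R=R_1+R_2+R_3$ consist of three distinct fibers of $x$, and $T=T_1+T_2+T_3$ of three distinct fibers of $t$. We call $(b,N,R,T)$ a \emph{tangent configuration} if
\begin{itemize}
\item[(a)] the curves $M$ and $N$ are smooth;
\item[(b)] each $R_i$ is tangent to $M$, and each $T_j$ is tangent to $N$;
\item[(c)] the points of contact of $R$ with $M$ lie off $b\cup T$, and those of $T$ with $N$ lie off $b\cup R$.
\end{itemize}
\end{definition}

A smooth curve of bidegree $(2,2)$ has genus one and is tangent to four fibers of each projection. So (a) leaves sixteen choices of $(R,T)$ satisfying (b).

\begin{lemma}\label{lem:general}
For general $(b,N)$, all sixteen choices are tangent configurations.
\end{lemma}

\begin{proof}
The conditions are open in $(b,N)$, so it is enough to satisfy them one at a time. They are symmetric under the exchange of $(x,M)$ and $(t,4N)$. Fix a smooth $N$ and a point $o$ where it is tangent to a fiber of $t$. A general $b$ avoids $o$. The fiber of $x$ through $o$ meets $N$ in two distinct points. For small $b$ it meets $M$ in two distinct points as well, so it is not one of the $R_i$.
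\end{proof}

The space $\mathfrak M$ of Corollary \ref{cor:moduli} is a rational quotient of the variety of tangent configurations by $\GL_2\times\GL_2$.

We can move $R$ to $\{x=0,1,\infty\}$. Let $\sT$ be the variety of all pairs $(b,M)$ such that the restrictions of $M$ to these three lines are squares. Since $M$ is determined by the three restrictions, and these can be prescribed freely, $\sT$ is irreducible of dimension $4+3\cdot2=10$. The group $\GL_2$ acts on $\sT$ through the coordinates of $\P^1_t$. By Lemma \ref{lem:general}, a general point of $\sT$ gives a tangent configuration for each of the four choices of $T$.

\subsection{The double cover and its crepant resolution}\label{subsec:resolution}

Fix a tangent configuration. Let $Y_0\to\P^1\times\P^1$ be the $\P^1$-bundle compactifying the total space of $\sO(1,1)$, with fiber coordinate $w$. It contains the sections $Z=\{w=0\}$ and $Z_\infty=\{w=\infty\}$, and the surface
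$$
G:\quad (w-b)^2-4N=w(w-2b)+M=0 .
$$
This surface is the double cover of $\P^1\times\P^1$ branched along $N$, hence smooth. We write $R_i,T_j$ also for their preimages in $Y_0$. Equation \eqref{eq:main} defines the double cover of $Y_0$ branched along
$$
B=R+T+Z+Z_\infty+G .
$$
We have $G\sim2Z$, $Z\sim Z_\infty+(1,1)$ and $-K_{Y_0}\sim Z+Z_\infty+(2,2)$. Therefore $B\sim-2K_{Y_0}$.

\begin{lemma}\label{lem:local}
The divisor $B$ has simple normal crossings except at six points.
\begin{itemize}
\item[(1)] There is one point on each $R_i$ where, in suitable local coordinates $(r,v,m)$, the components through it are $R_i=\{r=0\}$, $Z=\{v=0\}$ and $G=\{v+r+m^2=0\}$.
\item[(2)] There is one point on each $T_j$ where, in suitable local coordinates $(r,g,h)$, the components through it are $T_j=\{r=0\}$ and $G=\{r=gh\}$.
\end{itemize}
The curve $Z\cap G$ is isomorphic to $M$. Each $T_j\cap G$ consists of two smooth rational curves meeting at the point in (2). All other nonempty intersections of two components are smooth rational curves.
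\end{lemma}

\begin{proof}
On $T_j$ we have $4N=n^2$ for a linear form $n$, so $M=(b-n)(b+n)$. By (c) the forms $b$ and $n$ are independent there. Hence $T_j$ is transversal to $M$, and $T_j\cap G$ consists of the two curves $w=b\pm n$. In the same way $R_i$ is transversal to $N$, so $R_i\cap G$ is smooth and rational. By (c), no point $R_i\cap T_j$ lies on $M$ or $N$.

Along $Z\cap G$, the equations of $Z$ and $G$ generate the ideal $(w,M)$. Outside $N$ the surface $G$ is \'etale over $\P^1\times\P^1$, and over $N$ its equation has differential $-4\,dN$. It follows that $B$ has normal crossings, except at $w=0$ over the points of contact of $R$ with $M$ and at $w=b$ over the points of contact of $T$ with $N$.

At the first kind of point write $M=r+m^2$ with $r$ a local equation of $R_i$, and put $v=w(w-2b)$; recall that $b\neq0$ there. At the second kind write $4N=r+n^2$ with $r$ a local equation of $T_j$, and put $g=w-b-n$, $h=w-b+n$.
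\end{proof}

We now follow the usual procedure for double covers, as in \cite[\S2]{SXZ}. First blow up the six disjoint curves $R_i\cap Z$ and $T_j\cap G$. Then blow up, in this order, the strict transforms of
$$
R\cap Z_\infty,\qquad R\cap G,\qquad T\cap Z,\qquad T\cap Z_\infty,\qquad R\cap T .
$$
Call the result $Y$. At its general points each center lies on exactly two components of $B$, which meet transversally. So $K+\frac12B$ is preserved under pullback, and the new branch divisor is the strict transform of $B$. Let
$$
X\longrightarrow Y
$$
be the double cover branched along it. This is the threefold of Theorem \ref{thm:main}. Its construction involves no choices.

\begin{proposition}\label{prop:sing}
The threefold $X$ is projective with trivial canonical sheaf. Its singular locus consists of a curve of transversal $A_1$-singularities, isomorphic to $M$, and nine nodes.
\end{proposition}

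\begin{proof}
Near a point of normal crossings, the blow-ups preserve normal crossings and separate the two components concerned. It remains to look at the six special points.

In case (1), use the chart $v=rv'$. The strict transform of $Z$ is $v'=0$, and that of $G$ is $r(v'+1)+m^2=0$. They meet transversally, and the latter has a node at $r=m=0$, $v'=-1$. The other chart is symmetric. The node lies on no other component and gives one node of $X$.

In case (2), we blow up the ideal $(r,gh)$. In the chart $gh=r\lambda$ the ambient threefold has a node at the origin. The strict transforms of $G$ and $T_j$ are the disjoint smooth surfaces $\lambda=1$ and $\lambda=\infty$. So this node lies off the branch divisor and gives two nodes of $X$.

At the end, the only two components which still meet are $Z$ and $G$. They meet transversally along a copy of $M$. Finally $K_X$ is the pullback of $K_Y+\frac12B\sim0$.
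\end{proof}

We use three further models. Blowing up the two components of each $T_j\cap G$ one after the other gives a projective small resolution of $Y$. Let $\tilde Y$ be its blow-up along $Z\cap G$, and let $\tilde X\to\tilde Y$ be the double cover. Then $\tilde X$ is projective and has three nodes. Let $\hat X$ be a small resolution of $\tilde X$. It is a Moishezon manifold with trivial canonical bundle. The map
$$
\pi:\hat X\longrightarrow X
$$
contracts nine rational curves and a $\P^1$-bundle $F\to M$. Blowing up the nine curves gives the blow-up $X^+$ of $X$ along its reduced singular locus. This is a smooth projective threefold with $H^3(X^+,\Z)=H^3(\hat X,\Z)$.

\begin{proposition}\label{prop:pi1}
The smooth locus $X^{reg}$ and the manifold $\hat X$ are simply connected. In particular $X$ is a CY threefold.
\end{proposition}

\begin{proof}
We use the following case of \cite[Lemma 1.5]{N}. If a morphism from a smooth variety to $\P^1$ has a section and a connected general fiber, then the fundamental group of the variety is a quotient of that of the general fiber.

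A general fiber $K$ of $\tilde X\to\P^1_t$ is a K3 surface. It is elliptic over $\P^1_x$, with zero section $Z_\infty$. It has three fibers of type $I_0^*$ over $R$, two of type $I_2$ over $M$, and two of type $I_1$ over $N$. The surface $K^\circ=K\setminus F$ is obtained by deleting the components of the $I_2$-fibers which miss the zero section. So $\pi_1(K^\circ)$ is generated by the loops in a smooth elliptic fiber. We can take this fiber in a simply connected neighborhood of an $I_0^*$-fiber, so $\pi_1(K^\circ)=1$.

Now $X^{reg}\to\P^1_t$ has general fiber $K^\circ$, and a general line $x=\mathrm{const}$ in $Z_\infty$ is a section. Hence $\pi_1(X^{reg})=1$. This group surjects onto $\pi_1(\hat X)$.
\end{proof}

\subsection{Hodge structure and deformations}

Moishezon manifolds have a Hodge decomposition \cite[\S5]{De}. By Proposition \ref{prop:pi1} and Serre duality, $h^{0,1}(\hat X)=h^{0,2}(\hat X)=0$.

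\begin{proposition}\label{prop:hodge}
We have $h^{1,1}(\hat X)=34$ and $h^{2,1}(\hat X)=7$. Moreover $H^2(\hat X,\Q)$ is the pullback of $H^2(\tilde Y,\Q)$.
\end{proposition}

The proof is given in Section \ref{subsec:hodge}. Put
$$
V(X)=\ker\big(H^3(\hat X,\Q)\to H^3(F,\Q)\big).
$$
The normal bundle of $F$ is $K_F$, of degree $-2$ on the rulings. So the Gysin map followed by restriction, $H^1(F)(-1)\to H^3(\hat X)\to H^3(F)$, is bijective. Thus
\begin{equation}\label{eq:splitting}
H^3(\hat X,\Q)=V(X)\oplus H^1(M,\Q)(-1),
\end{equation}
and $V(X)$ has Hodge numbers $(1,6,6,1)$. The map $\pi$ is semismall, and $M$ is its only relevant singular stratum. Hence \eqref{eq:splitting} is the splitting of the decomposition theorem, and $V(X)=IH^3(X,\Q)$.

\begin{lemma}\label{lem:def}
There is a natural injection $H^1(X,T_X)\to H^1(\hat X,T_{\hat X})$. Contraction with a holomorphic volume form sends its image into $V(X)^{2,1}$. In particular $\dim H^1(X,T_X)\le6$.
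\end{lemma}

\begin{proof}
A local vector field on $X$ preserves the ideal of the singular curve, so it lifts to the blow-up and is tangent to $F$. It extends across the nine exceptional curves by Hartogs' theorem. Therefore $T_X=\pi_*T_{\hat X}(-\log F)$, and $H^1(X,T_X)$ injects into $H^1(T_{\hat X}(-\log F))$ by the Leray spectral sequence. Contraction with the volume form gives an exact sequence
$$
0\to T_{\hat X}(-\log F)\to\Omega^2_{\hat X}\to\Omega^2_F\to0 .
$$
Since $H^0(\Omega^2_F)=0$, it identifies $H^1(T_{\hat X}(-\log F))$ with $V(X)^{2,1}$.
\end{proof}

\section{Type C canonical variation and Prym varieties}\label{sec:prym}

Let $\Lambda$ be a symplectic lattice of type $(1,1,2)$, and let $\Gamma\subset\Sp(\Lambda)$ be the principal congruence subgroup of level $4$. Then $\mathcal A=\Gamma\backslash\HH_3$ carries a universal polarized abelian scheme with level structure. The primitive part of its third cohomology is Gross's variation $\V_{can}$ (see \cite{G,FL}). We need two standard properties of it. It has rank $14$, and its monodromy is absolutely irreducible, being the restriction to $\Gamma$ of the third fundamental representation of $\Sp_6$. Its Higgs field
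\begin{equation}\label{eq:higgs}
T_{\mathcal A}\longrightarrow\mathrm{Hom}(\V_{can}^{3,0},\V_{can}^{2,1})
\end{equation}
is an isomorphism.

Let $\varepsilon:C\to E$ be a double cover of a curve of genus one, branched in six points. Its Prym variety $P=\ker(\mathrm{Nm}:JC\to JE)$ is an abelian threefold with a polarization of type $(1,1,2)$. The group $H^1(P,\Q)$ is the anti-invariant part of $H^1(C,\Q)$.

\begin{theorem}[Marcucci--Naranjo \cite{MN}]\label{thm:MN}
The Prym map from the moduli space of such covers to the moduli space of abelian threefolds with a polarization of type $(1,1,2)$ is birational.
\end{theorem}

\begin{proposition}\label{prop:curve}
Let $k=\C(\mathcal A)$. The universal abelian threefold over $k$ is the Prym variety of a double cover $C\to E$ defined over $k$, whose branch points $p_1,\dots,p_6$ are $k$-rational.
\end{proposition}

\begin{proof}
The only nontrivial automorphism of a general cover is its covering involution. It acts on $P$ by $-1$, which is the only nontrivial automorphism of a general polarized abelian variety. So by Theorem \ref{thm:MN} the Prym map is an isomorphism between dense open substacks. This gives $C\to E$ over $k$.

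For the branch points we use Mumford's description of $P[2]$ in \cite{Mu}. Work over $\bar k$, and let $\tilde p_i\in C$ lie over $p_i$. For a subset $I\subset\{1,\dots,6\}$ of even cardinality, choose $\delta\in\Pic E$ with $2\delta=\sum_Ip_i$. Then $\sum_I\tilde p_i-\varepsilon^*\delta$ defines a class $e_I\in P[2]/\varepsilon^*JE[2]$, which is independent of $\delta$ and additive in $I$. If $e_I=0$, then $\sum_I\tilde p_i$ is the divisor of an invariant or anti-invariant section of a line bundle pulled back from $E$. This forces $I$ to be empty or everything. So the fifteen classes $e_{\{i,j\}}$ are distinct. The Galois group of $k$ fixes $P[2]$, because of the level structure. It therefore fixes every pair $\{p_i,p_j\}$, and hence every $p_i$.
\end{proof}

\section{The symmetric cube and factorization of the period map}\label{sec:cube}

Throughout this section $C\to E$ is the cover over $k$ given by Proposition \ref{prop:curve}.

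\subsection{Six lines moving over an elliptic curve}

Put $\Sigma=\Sym^3E$ and $D_i=p_i+\Sym^2E\subset\Sigma$. Then $\Sigma=C^3/((\Z/2)^3\rtimes S_3)$. Let $H=(\Z/2)^2\rtimes S_3$ be the subgroup in which the covering involution is applied to an even number of factors, and put
$$
\tilde\Sigma=C^3/H .
$$
The only elements outside $H$ which fix a divisor pointwise are the covering involutions of the three factors. So $\tilde\Sigma\to\Sigma$ is a double cover branched exactly along $\sum D_i$. By the K\"unneth formula,
\begin{equation}\label{eq:forms}
H^{3,0}(C^3)^H=\textstyle\bigwedge^3H^{1,0}(E)\oplus\bigwedge^3H^{1,0}(P)=\bigwedge^3H^{1,0}(P).
\end{equation}

Let $J=\Pic^3E$. After choosing a Poincar\'e bundle, $\Sigma\to J$ is the bundle of lines in a vector bundle $\sW$ of rank three, with fiber $H^0(E,\xi)$ over $\xi\in J$. Evaluation at $p_i$ is a surjection $L_i:\sW\to\sL_i$ onto a line bundle, and $D_i=\{L_i=0\}$. So a general fiber of $\tilde\Sigma\to J$ is a double plane branched along six lines, as in \cite{MSY}.

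For $I=\{i,j,l\}$ put $p_I=L_i\wedge L_j\wedge L_l$. This is the determinant of the evaluation map $H^0(\xi)\to\xi|_{p_i+p_j+p_l}$. Its divisor is therefore a theta divisor of $J$, namely the reduced point $\xi_I=p_i+p_j+p_l$. The twenty points $\xi_I$ are distinct, because the $p_i$ are general. The products $p_Ip_{I^c}$ are sections of one line bundle
$$
\sH=(\det\sW)^{-2}\otimes\sL_1\otimes\dots\otimes\sL_6 ,
$$
which thus has degree two. A basis $t_0,t_1$ of $H^0(J,\sH)$ defines a double cover
$$
t:J\longrightarrow\P^1_t .
$$
The point of the construction is that \emph{each product $p_Ip_{I^c}$ is a linear form in $t_0,t_1$}. The covering involution $\sigma$ of $t$ exchanges $\xi_I$ and $\xi_{I^c}$, just as association exchanges complementary Pl\"ucker coordinates \cite{DO}.

\subsection{The configuration attached to a double cover}

Over the function field $k(J)$ we choose bases of $\sW$ and of the $\sL_i$ such that, in affine coordinates $(u,z)$ on the plane,
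$$
L_5=1,\qquad L_6=u,\qquad L_i=z-\alpha_i\quad(1\le i\le4),
$$
where $\alpha_i=\gamma_iu+\beta_i$ with $\gamma_i,\beta_i\in k(J)$, and $\alpha_4=0$. Then $k(\Sigma)=k(J)(u,z)$. The bases determine a rational section $e$ of $\sH$. We regard a section of $\sH^d$ as a function on $J$ by dividing it by $e^d$.

Write $\alpha_{ij}=\alpha_i-\alpha_j=\gamma_{ij}u+\beta_{ij}$. Expanding the determinants gives $\gamma_{ij}=\pm p_{ij5}$ and $\beta_{ij}=\pm p_{ij6}$. Hence
\begin{equation}\label{eq:linear}
\gamma_{ij}\beta_{i'j'}\ \text{ is a linear form in }t_0,t_1\text{ whenever }\{i,j,i',j'\}=\{1,2,3,4\}.
\end{equation}
For a variable $x$, define polynomials $a,b,c\in k(J)[x]$ of degree at most one by
\begin{equation}\label{eq:q}
q:=x\,\alpha_{24}\alpha_{31}+\alpha_{14}\alpha_{23}=au^2+bu+c ,
\end{equation}
and put $N=ac$ and $M=b^2-4N$.

\begin{lemma}\label{lem:forms}
\begin{itemize}
\item[(1)] $b$ and $N$ are forms of bidegrees $(1,1)$ and $(2,2)$ on $\P^1_x\times\P^1_t$, and $(b,M)\in\sT(k)$.
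\item[(2)] The discriminant $\Delta(t)$ of $N$ with respect to $x$ has four distinct zeros, which are the branch points of $J\to\P^1_t$. In particular $N$ is smooth.
\end{itemize}
\end{lemma}

\begin{proof}
(1) At $x=\infty,0,1$ the quadric $q$ becomes $\alpha_{24}\alpha_{31}$, $\alpha_{14}\alpha_{23}$ and $\alpha_{34}\alpha_{21}$ respectively. Each has the shape $\alpha_{ij}\alpha_{i'j'}$ of \eqref{eq:linear}. With the linear forms $m=\gamma_{ij}\beta_{i'j'}$ and $m'=\gamma_{i'j'}\beta_{ij}$, at each of these three values of $x$ we get
$$
b=m+m',\qquad N=mm',\qquad M=(m-m')^2 .
$$
As $b$ and $N$ have degrees at most one and two in $x$, the claim follows by interpolation.

(2) Write $a=a_1x+a_2$ and $c=c_1x+c_2$. Then $\Delta=(a_1c_2-a_2c_1)^2$, where
$$
a_1c_2=\pm p_{245}\,p_{135}\,p_{146}\,p_{236},\qquad a_2c_1=\pm p_{136}\,p_{246}\,p_{235}\,p_{145}
$$
are sections of $\sH^2$. By (1) their sum and their product are polynomials in $t_0,t_1$, so $\sigma$ permutes the two sections. It exchanges their divisors, which are different, so it exchanges the sections. Hence $a_1c_2-a_2c_1$ is a nonzero anti-invariant section of $\sH^2=t^*\sO(2)$. Its divisor has degree four and contains the four fixed points of $\sigma$. This proves the claim on $\Delta$. A curve of bidegree $(2,2)$ with separable discriminant is smooth.
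\end{proof}

We now specialize the variable $x$ to a function on $\Sigma$, and introduce a second function:
\begin{equation}\label{eq:xw}
x=\frac{\alpha_1(z-\alpha_2)}{\alpha_2(z-\alpha_1)},\qquad w=\frac qu=au+b+\frac cu .
\end{equation}
Then
\begin{equation}\label{eq:sqrtG}
(w-b)^2-4N=\Big(au-\frac cu\Big)^2 .
\end{equation}

\begin{lemma}\label{lem:identity}
Modulo squares in $k(\Sigma)^*$,
$$
x(1-x)\,w\,\big((w-b)^2-4N\big)\equiv L_1L_2\cdots L_6 .
$$
\end{lemma}

This is a short calculation, which we give in Section \ref{subsec:identity}. We put $R=x(1-x)$, viewed as a cubic form vanishing at $0,1,\infty$. The remaining factor $T$ of \eqref{eq:main} comes from the poles of our trivializations.

\begin{proposition}\label{prop:map}
Up to a scalar, there is exactly one cubic factor $T$ of $\Delta$ such that
$$
\bar k(\tilde\Sigma)=\bar k(\Sigma)\big(\sqrt{\varphi_T}\big),\qquad\varphi_T=T(t_0,t_1)\,L_1\cdots L_6 .
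$$
It can be normalized so that $T$ and this equality are defined over $k$. The functions $x,t,w$ then define a dominant rational map over $k$ from $\tilde\Sigma$ to the threefold \eqref{eq:main}. The function field of $\tilde\Sigma$ is obtained from that of \eqref{eq:main} by adjoining square roots of $\Delta$ and of $(w-b)^2-4N$.
\end{proposition}

\begin{proof}
We first work over $\bar k$. Let $e_i$ be the chosen rational section of $\sL_i$. The function $L_i=L_i/L_5$ has divisor $D_i-D_5-\dv\,e_i+\dv\,e_5$, where divisors on $J$ are pulled back to $\Sigma$. Since $\dv\,e\equiv\sum\dv\,e_i$ modulo $2$, we get
$$
\dv(L_1\cdots L_6)\equiv\textstyle\sum D_i+\dv\,e\pmod 2 .
$$
Let $T$ be any cubic factor of $\Delta$. By Lemma \ref{lem:forms}(2), the section $T(t_0,t_1)$ of $\sH^3$ has three double zeros. So the divisor of the corresponding function is congruent to $\dv\,e$ modulo $2$. Thus $\sqrt{\varphi_T}$ defines a double cover of $\Sigma$ branched exactly along $\sum D_i$.

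Such covers form a torsor under $\Pic(\Sigma)[2]=\Pic(J)[2]$, so there are four of them. If $T,T'$ are two non-proportional cubic factors, then $\varphi_T/\varphi_{T'}$ has divisor $2(\xi-\xi')$ for distinct points $\xi,\xi'\in J$. As $\xi-\xi'$ is not principal, this function is not a square. Hence the four cubic factors give the four covers, and exactly one of them gives $\tilde\Sigma$.

By uniqueness this $T$ may be taken with coefficients in $k$. An element of $k(\Sigma)^*$ which becomes a square over $\bar k$ is a constant times a square. So after rescaling $T$ we have $k(\tilde\Sigma)=k(\Sigma)(\sqrt{\varphi_T})$. By Lemma \ref{lem:identity}, this field is $k(\Sigma)(y)$ for a function $y$ satisfying \eqref{eq:main}.

It remains to recover $k(\Sigma)$. We have $k(J)=k(t,\sqrt\Delta)$ by the proof of Lemma \ref{lem:forms}. The function $u$ is recovered from $x$, $w$ and $au-c/u$, which is a square root of $(w-b)^2-4N$ by \eqref{eq:sqrtG}. Finally $z$ is recovered from $x$ and $u$. This proves the last assertion. It also shows that $x,t,w$ are algebraically independent, so the map is dominant.
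\end{proof}

\subsection{A general configuration comes from a double cover}

We spread out the constructions above over a dense open subset $S\subset\mathcal A$. In particular we get a morphism $\psi=(b,M):S\to\sT$.

\begin{proposition}\label{prop:dominant}
The set $\GL_2\cdot\psi(S)$ is dense in $\sT$. Hence $(b,N,R,T)$ is a tangent configuration for general $s\in S$.
\end{proposition}

\begin{proof}
For a threefold $W$, let $\mathrm{Tr}(W)$ be the smallest rational sub Hodge structure containing $H^{3,0}$ in the third cohomology of a smooth projective model. It is a birational invariant. By \eqref{eq:forms}, $\mathrm{Tr}(\tilde\Sigma_s)$ embeds in $\bigwedge^3H^1(P_s,\Q)$, with $(3,0)$-part $\bigwedge^3H^{1,0}(P_s)$.

Fix $W$, suppose that $\tilde\Sigma_s$ is birational to $W$, and let $\tau\in\HH_3$ lie over $s$. Then some $\Q$-linear map $\mathrm{Tr}(W)\to\bigwedge^3\Lambda_\Q^\vee$ sends $H^{3,0}(W)$ onto the Pl\"ucker point of the Lagrangian subspace $\tau$. There are only countably many $\Q$-linear maps, so there are only countably many such $s$.

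By the last assertion of Proposition \ref{prop:map}, the $\GL_2$-orbit of $\psi(s)$ determines the birational type of $\tilde\Sigma_s$ up to the four choices of $T$. So the preimage in $S$ of each orbit is countable. The stabilizer of $\psi(s)$ in $\GL_2$ is finite, since it preserves the separable quartic $\Delta$. Therefore the map $\GL_2\times S\to\sT$ has countable fibers. Both sides are irreducible of dimension $10$, so it is dominant. The last statement follows from Section \ref{subsec:config}.
\end{proof}

\section{Gross's geometric realization problem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:smooth}]
By Proposition \ref{prop:dominant} we may shrink $S$ so that $(b,N,R,T)$ is a tangent configuration at every point. The construction of Section \ref{subsec:resolution} gives a projective family $f:\mathcal X\to S$. After shrinking $S$ again, the singular loci of the fibers form a smooth scheme over $S$. Then $f$ is locally trivial in the analytic topology, by the Morse lemma with parameters, and the $X_s^+$ form a smooth projective family. So the spaces $V(X_s)=IH^3(X_s,\Q)$ form a variation of Hodge structure $\V$, which has rank $14$ by \eqref{eq:splitting}. Part (1) of Theorem \ref{thm:main} follows from Propositions \ref{prop:sing} and \ref{prop:pi1}.

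Proposition \ref{prop:map} gives a dominant $H$-invariant rational map $C^3\dashrightarrow X^+$ over $k$. After shrinking $S$, pullback by its graph is a morphism of variations from $\V$ to $H^3(C_s^3,\Q)$. We compose it with the K\"unneth projection to $\bigwedge^3H^1(P_s,\Q)$ and with the projection to the primitive part. This gives a morphism of variations of Hodge structure
$$
\theta:\V\longrightarrow\V_{can}|_S .
$$
The holomorphic $3$-form of $X_s^+$ pulls back to a nonzero $H$-invariant form. By \eqref{eq:forms} this form spans $\bigwedge^3H^{1,0}(P_s)$, which is primitive. So $\theta\ne0$. Since $\pi_1(S)$ surjects onto $\Gamma$, the local system $\V_{can}|_S$ is irreducible. Both sides have rank $14$, so $\theta$ is an isomorphism. This proves (2).

For (3), choose the resolutions $\hat X_s$ in a smooth family near a given point. Local lifts of a vector field from $S$ to $\mathcal X$ lift further to this family, as in the proof of Lemma \ref{lem:def}. Hence the composition
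$$
T_sS\to H^1(X_s,T_{X_s})\to H^1(\hat X_s,T_{\hat X_s})\simeq\mathrm{Hom}\big(H^{3,0}(\hat X_s),H^{2,1}(\hat X_s)\big)
$$
is the Higgs field of $\V$. It is injective by (2) and \eqref{eq:higgs}. Since $\dim S=6$, Lemma \ref{lem:def} shows that the first map is bijective. As $S$ is smooth, its germ at $s$ is then the base of the semiuniversal locally trivial deformation \cite{FK}.

By the theorem of Baily and Borel, the proper closed subset $\mathcal A\setminus S$ lies in the divisor of a nonzero modular form $\Phi$. We replace $S$ by the complement of this divisor. This completes the proof of Theorem \ref{thm:main}. Theorem \ref{thm:smooth} follows from (2), \eqref{eq:splitting} and Propositions \ref{prop:pi1} and \ref{prop:hodge}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:abelian}]
Any two rational symplectic spaces of dimension six are isomorphic. So the polarized Hodge structure $H^1(A,\Q)$ determines an orbit of $\Sp_6(\Q)$ in $\HH_3$. This orbit is dense and therefore contains a point where $\Phi\ne0$. For its image $s\in S$ we have $IH^3(X_s,\Q)\simeq H^3(A,\Q)_{pr}$.
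\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moduli}]
The statements on monodromy and complex multiplication follow from Theorem \ref{thm:main}(2).

A double cover of $E$ with ordered branch points is given by $p_1,\dots,p_6$ and a class $\eta\in\Pic^3E$ with $2\eta=\sum p_i$. These data form an irreducible variety, since $p_6$ is determined by the others, and $S$ dominates it. For fixed $(E,p_i)$, the four choices of $\eta$ give four different covers $\tilde\Sigma$, as one sees by restricting to a curve $E+p+p'\subset\Sigma$. So they give all four choices of $T$. Together with Proposition \ref{prop:dominant}, this shows that $S$ has dense image in $\mathfrak M$. Hence $\mathfrak M$ is irreducible and $\C(\mathfrak M)\subset\C(\Gamma\backslash\HH_3)$.

Let $\rho$ be the faithful $14$-dimensional representation of $\Sp_6$. The integral classes in $V(X_s)$ form a $\Gamma$-invariant lattice in it. Let $\Gamma_0\subset\Sp_6(\Q)$ be the stabilizer of this lattice, an arithmetic group containing $\Gamma$. Suppose that two very general points $s,s'$ have the same image in $\mathfrak M$. Then $X_s\simeq X_{s'}$, which gives a Hodge isometry $g$ of the lattice. It normalizes the Hodge group $\rho(\Sp_6)$. This group has no outer automorphisms, acts absolutely irreducibly, and contains $-1$. So $g\in\rho(\Gamma_0)$, and $s,s'$ have the same image in $\Gamma_0\backslash\HH_3$. It follows that
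$$
\C(\Gamma_0\backslash\HH_3)\subset\C(\mathfrak M)\subset\C(\Gamma\backslash\HH_3).
$$
By Galois theory, $\C(\mathfrak M)=\C(\Gamma'\backslash\HH_3)$ for a group $\Gamma'$ between $\Gamma$ and $\Gamma_0$.
\end{proof}

\begin{remark}
For very general $s$, the threefold $X_s$ is not even birational to a finite quotient $A/K$ of an abelian threefold. Otherwise $V(X_s)$ would embed in $H^3(A,\Q)$, so the Hodge group of $A$ would be $\Sp_6$ and $\mathrm{End}(A)=\Z$. Since $K$ must preserve the $3$-form, it would consist of translations. This contradicts Proposition \ref{prop:pi1}.
\end{remark}

\begin{remark}\label{rem:nonkahler}
The three exceptional curves of $\hat X\to\tilde X$ map to points of $\tilde Y$. By Proposition \ref{prop:hodge} they are zero in $H_2(\hat X,\Q)$. So $\hat X$ is not K\"ahler, and $\tilde X$ is a $\Q$-factorial terminal model. Birational minimal threefolds have the same analytic singularities \cite{K}, so $X$ has no projective crepant resolution.
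\end{remark}

\section{Two calculations}

\subsection{The Hodge numbers}\label{subsec:hodge}

We prove Proposition \ref{prop:hodge}, keeping the notation of Section \ref{subsec:resolution}. Write $\chi$ for the topological Euler characteristic.

\begin{lemma}\label{lem:euler}
We have $b_2(\tilde Y)=34$ and $\chi(\hat X)=54$.
\end{lemma}

\begin{proof}
The threefold $Y_0$ has $b_2=3$ and $\chi=8$. We obtain $\tilde Y$ from it by blowing up one elliptic curve and $30$ smooth rational curves. Indeed there are nine curves in $R\cap T$, nine in $R\cap(Z+Z_\infty+G)$, six in $T\cap(Z+Z_\infty)$ and six in $T\cap G$. So $b_2(\tilde Y)=34$ and $\chi(\tilde Y)=68$.

The branch divisor $\tilde B\subset\tilde Y$ is the disjoint union of the strict transforms of the nine components of $B$. Eight of these components are ruled over $\P^1$ and have $\chi=4$, while $\chi(G)=2\cdot4-\chi(N)=8$. The total is $40$. Blowing up a smooth curve on a smooth surface does not change the surface. So the components change only at points where three of them meet.

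At a transversal triple point, the first center passing through it blows up one point on the third surface, and then the triple point disappears. The numbers of such points are
$$
\begin{array}{c|c|c|c}
R\cap T\cap Z&R\cap T\cap Z_\infty&R\cap T\cap G&T\cap Z\cap G\\ \hline
9&9&18&6
\end{array}
$$
and they contribute $42$. The only other triple points are the three points of Lemma \ref{lem:local}(1). At each of them, by the proof of Proposition \ref{prop:sing}, a point of $G$ is replaced by a projective line. Hence $\chi(\tilde B)=40+42+3=85$, and
$$
\chi(\tilde X)=2\cdot68-85=51,\qquad\chi(\hat X)=51+3=54 .\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:MW}
For a very general tangent configuration, the elliptic curve \eqref{eq:main} over $\C(x,t)$ has no point of infinite order.
\end{lemma}

\begin{proof}
Such a point would keep infinite order on a very general line $t=\mathrm{const}$. On that line we have the elliptic K3 surface
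$$
y^2=x(1-x)\,w\,\big((w-b_0)^2-4N_0\big).
$$
By the description of $\sT$, here $b_0$ and $N_0$ are very general polynomials in $x$ of degrees one and two. There are fibers of type $I_0^*$ over $0,1,\infty$, of type $I_2$ over the zeros of $M_0=b_0^2-4N_0$, and of type $I_1$ over the zeros of $N_0$. The last four points are in general position, because a general pencil of binary quadrics contains a square.

A K3 surface has only countably many elliptic fibrations, so these surfaces have four moduli. The projective K3 surfaces of Picard number at least $17$ form countably many families of dimension at most three. So our surface has Picard number at most $16$. The zero section and the components of the fibers already span a lattice of rank $2+3\cdot4+2=16$. By the Shioda--Tate formula the Mordell--Weil rank is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hodge}]
Locally on the space of tangent configurations the manifolds $\hat X$ form a smooth family. So we may compute Betti numbers for a very general configuration. Since $\hat X$ is Moishezon and $h^{0,2}=0$, the space $H^2(\hat X,\Q)$ is spanned by divisors. By Lemma \ref{lem:MW} it is spanned by the zero section and by the prime divisors which do not dominate $\P^1\times\P^1$.

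Let $D$ be one of these divisors and $D'$ its image in $\tilde Y$. Then $D'$ is a component of $\tilde B$, or an exceptional divisor of $\tilde Y\to Y_0$, or the strict transform of the ruled surface over a curve in $\P^1\times\P^1$ not contained in $R\cup T$. In the last two cases a general ruling of $D'$ meets $\tilde B$ transversally at some point. So in all cases $D$ is the only divisor over $D'$, and it is proportional to the pullback of $D'$.

Thus the injection $H^2(\tilde Y,\Q)\to H^2(\hat X,\Q)$ is bijective. By Lemma \ref{lem:euler},
$$
b_2(\hat X)=34,\qquad b_3(\hat X)=2+2\cdot34-54=16 .
$$
Since $h^{3,0}=1$, we get $h^{2,1}=7$.
\end{proof}

\subsection{The identity on the double plane}\label{subsec:identity}

\begin{proof}[Proof of Lemma \ref{lem:identity}]
Recall that $\alpha_4=0$. From \eqref{eq:xw} we find
$$
1-x=\frac{(\alpha_2-\alpha_1)\,z}{\alpha_2(z-\alpha_1)} .
$$
Substituting $x$ into \eqref{eq:q} gives
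$$
q=\alpha_1\,\frac{(z-\alpha_2)(\alpha_3-\alpha_1)+(z-\alpha_1)(\alpha_2-\alpha_3)}{z-\alpha_1}
=\frac{\alpha_1(\alpha_2-\alpha_1)(z-\alpha_3)}{z-\alpha_1}.
$$
Since $w=q/u$, multiplying these expressions yields
$$
x(1-x)\,w=\left(\frac{\alpha_1(\alpha_2-\alpha_1)}{u\,\alpha_2(z-\alpha_1)^2}\right)^{2}u\,z\,(z-\alpha_1)(z-\alpha_2)(z-\alpha_3).
$$
The right-hand side is a square times $L_1\cdots L_6$. The factor $(w-b)^2-4N$ is a square by \eqref{eq:sqrtG}.
\end{proof}

\end{document}
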